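\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\lgam}{l^{\gamma}_{\searrow}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{On Critical Windows of Nearly Multiplicative Coalescents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Marcus--Lushnikov process has a critical window for every homogeneous kernel in a neighbourhood of $xy$, for instance $(xy)^a$ with $a<1$ close to $1$. In this window the block masses converge to an eternal coalescent. This extends Aldous' limit theorem for critical random graphs to kernels that have no random graph representation. The exponents depend on the kernel, and for $(xy)^a$ they differ from the classical predictions. We also construct the coalescent as a Feller process with all moments for a class of gelling kernels of any degree in $(1,2]$. The proofs combine a Lipschitz bound for a killed semigroup, a comparison with Poisson configurations, and a contraction estimate for Smoluchowski's equation.
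\end{abstract}

\subjclass[2020]{Primary 60J90, 05C80; secondary 60K35, 45K05}
\keywords{Multiplicative coalescent, Marcus--Lushnikov process, gelation, critical window, moment estimates}

\maketitle

\section{Introduction}

The starting point of this work is the paper \cite{KL} of Konarovskyi and Limic. They show that the $l^2$ norm of a multiplicative coalescent has all moments at all times, and that the norm of each extremal eternal version has a second moment. Like most of the theory founded in \cite{A97,AL}, these results rest on representations of the process by a random graph and by the excursions of a L\'evy-type path. Both representations are lost when the merging rate $xy$ is perturbed.

Aldous \cite{A98,A99} raised the problem of what survives for other gelling kernels. Is there a Feller process with infinitely many blocks? Is the giant block born in a critical window, and is this window described by a standard eternal coalescent? We answer the first question for a large class of kernels, and the second for all kernels of this class that are close to $xy$.

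For $\eps>0$ let $\cK_\eps$ be the set of kernels $K(x,y)=xy\,k(x,y)$ that are homogeneous of some degree $\gamma\in(1,2]$, where $k>0$ is symmetric and $C^3$ on $(0,\infty)^2$, $k(1,1)=1$, and
\begin{equation}\label{E:class}
|x^j\partial_x^jk(x,y)|\le\eps\,k(x,y),\quad j=1,2,3,\qquad
k(x,y)\le(1+\eps)(x\wedge y)^{\gamma-2}.
\end{equation}
The last bound says that $K$ is at most linear in the larger mass. The kernels $\frac12(x^ay^{a'}+x^{a'}y^a)$ with $a,a'\le1$ and $\gamma=a+a'\in(1,2)$ belong to $\cK_{6(2-\gamma)}$. If such a kernel is multiplied by an even function of $\log(x/y)$ that equals $1$ at the origin and is $C^3$-close to $1$, the parameter $\eps$ changes only slightly.

In a finite \emph{$K$-coalescent}, any two blocks of masses $x$ and $y$ are replaced at rate $K(x,y)$ by one block of mass $x+y$. Let $\lgam$ be the set of non-increasing non-negative sequences $\bx$ with $S(\bx):=\sum_ix_i^\gamma<\infty$. We give it the complete metric
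\[
d(\bx,\by)=\sum_i|x_i^\gamma-y_i^\gamma|,
\]
which induces the topology of the $l^\gamma$ norm. Our first result needs no smallness assumption. For $K=xy$ it reduces to the Feller property of \cite{A97} and to Theorem 1.1 of \cite{KL}.

\begin{theorem}\label{T:feller}
Let $K\in\cK_\eps$, with $\eps>0$ arbitrary. The finite $K$-coalescent has a unique extension to a c\`adl\`ag Markov process $\bX$ on $\lgam$ whose law on the Skorokhod space depends continuously on the initial state. For every initial state, $\E\,S(\bX(t))^p<\infty$ for all $t,p\ge0$.
\end{theorem}

The \emph{Marcus--Lushnikov process} $\bX^n$ starts from $n$ blocks of unit mass and has merging rates $K(x,y)/n$. For $K=xy$ it lists the component sizes of the Erd\H{o}s--R\'enyi graph process. The following is our main result.

\begin{theorem}\label{T:main}
There is $\eps_0>0$ with the following property. For every $K\in\cK_\eps$ with $\eps\le\eps_0$ there exist $t_g\in(0,\infty)$ and an exponent
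\begin{equation}\label{E:tau}
\tau=1+\tfrac34\gamma+O(\eps^2)
\end{equation}
such that, with $L_n=n^{1/(\tau-1)}$ and $w_n=nL_n^{-\gamma}$, the processes
\[
\bZ^n(t):=L_n^{-1}\bX^n(t_g+w_nt)
\]
converge in law to an eternal $K$-coalescent $(\bX^*(t),t\in\R)$. The convergence holds in $D([t_0,\infty),\lgam)$ for every $t_0\in\R$. As $t\to-\infty$, $|t|S(\bX^*(t))$ converges in probability to a constant in $(0,\infty)$.
\end{theorem}

We call $\bX^*$ the \emph{standard $K$-coalescent}. The next theorem shows that the giant block is indeed born in this window. Set
\begin{equation}\label{E:exponents}
\sigma=1+\gamma-\tau,\qquad
\beta=\frac{\tau-2}{\sigma}=\gamma-1+O(\eps^2),\qquad
\zeta=\frac{\tau-1}{\sigma}=3+O(\eps^2).
\end{equation}

\begin{theorem}\label{T:giant}
In the setting of Theorem \ref{T:main}, let $\delta_n\le t_g$ and $\delta_n/w_n\to\infty$. Then
\[
\frac{X^n_1(t_g-\delta_n)}{L_n}\to0\ \text{ in probability},\qquad
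\frac{X^n_1(t_g+\delta_n)}{n\delta_n^\beta}\ \text{ is tight in }(0,\infty).
\]
Moreover, $X_1^*(t)/t^\beta$ is tight in $(0,\infty)$ as $t\to\infty$.
\end{theorem}

Classical scaling theory \cite{DE} predicts $\tau=(\gamma+3)/2$, which corresponds to $L_n=n^{2/(1+\gamma)}$ and $\beta=1$. For $K=(xy)^{1-\eta}$ with small $\eta>0$, we find instead that the critical blocks have mass of order $n^{\frac23(1+\eta)+O(\eta^2)}$, and that $\beta=1-2\eta+O(\eta^2)$.

Gelation of Marcus--Lushnikov processes is known for wide classes of kernels \cite{Jeon,Rez,AIM}, and Aldous \cite{A98} studied the emergence of large blocks for one special family. These works do not resolve a critical window. Feller coalescents with kernels of degree at most one were constructed by Fournier and L\"ocherbach \cite{FL}, from whom we take the metric $d$; see also \cite{CF}.

For the deterministic equation, non-classical exponents were observed numerically by Lee \cite{Lee}. Breschi and Fontelos \cite{BF} constructed self-similar solutions with such exponents for $(xy)^{1-\eta}$; see also \cite{EF}. We therefore claim no novelty for the anomalous exponent of that self-similar solution. Theorems \ref{T:main} and \ref{T:giant} are perturbative, and we do not reach the whole range $1/2<a<1$ of product kernels.

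\subsection{Smoluchowski's equation}
Write $\la c,f\ra=\int f\,dc$ and $\Delta f(x,y)=f(x+y)-f(x)-f(y)$. Smoluchowski's equation is
\begin{equation}\label{E:smol}
\frac{d}{dt}\la c_t,f\ra=\frac12\iint K(x,y)\Delta f(x,y)\,c_t(dx)c_t(dy),\qquad c_0=\delta_1 .
\end{equation}
Put $A=1+\eps$, so that $K\le Axy$ on $\N^2$. By \cite[Theorem 2.1]{Norris} there is a unique maximal solution on an interval $[0,t_g)$ with locally bounded second moment, and this moment is unbounded if $t_g<\infty$. By the usual Gronwall argument all moments are locally bounded on $[0,t_g)$, and \eqref{E:smol} holds for every $f$ of polynomial growth.

We describe a measure $c$ by a typical mass $\xi$, a number of blocks $N$, and a \emph{shape} $g$:
\[
\xi=\frac{\la c,x^3\ra}{\la c,x^2\ra},\qquad N=\frac{\la c,x^2\ra}{\xi^2},\qquad
\la c,f\ra=N\la g,f(\xi\,\cdot)\ra .
\]
Thus $\la g,x^2\ra=\la g,x^3\ra=1$. The growth of perturbations will be governed by the functional
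\begin{equation}\label{E:R}
R(c)=\sup_{z>0}\la c,q_z\ra,\qquad
q_z(y)=A^2y^\gamma\Big(2+\frac2\gamma\Big(\frac yz\wedge\frac zy\Big)^{\gamma-1}\Big).
\end{equation}

\begin{proposition}\label{P:smol}
If $\eps$ is small enough and $K\in\cK_\eps$, then $t_g<\infty$, and there are $\tau$ satisfying \eqref{E:tau}, constants $\xi_*,N_*>0$ and a measure $g_*$ such that the following hold as $\delta=t_g-t\to0$.
\begin{itemize}
\item[(i)] $\xi(c_t)\sim\xi_*\delta^{-1/\sigma}$ and $N(c_t)\sim N_*\delta^{\zeta}$.
\item[(ii)] $g(c_t)\to g_*$ vaguely on $(0,\infty)$, and $\sup_{t<t_g}\la g(c_t),x^{7/4}+x^4\ra<\infty$.
\item[(iii)] $\limsup\delta R(c_t)<\kappa:=2.49$.
\end{itemize}
\end{proposition}

The proof is purely analytic and is given in Section \ref{S:smol}. In (iii) it only matters that $\kappa<5/2$.

\subsection{Poisson configurations}
We identify a configuration $\bx$ with the counting measure of its non-zero entries. On finite configurations the generator of the $K$-coalescent is
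\[
\Gamma u(\bx)=\sum_{i<j}K(x_i,x_j)\big(u(\bx^{ij})-u(\bx)\big),
\]
where $\bx^{ij}$ results from merging blocks $i$ and $j$. Let $D_xu(\bx)=u(\bx+\delta_x)-u(\bx)$. The next identity measures how far the coalescent is from preserving Poisson laws. It is a rigorous form of the Poisson representation used in physics \cite{GC}.

\begin{lemma}\label{L:poisson}
Let $(c_s)$ solve the differential equation in \eqref{E:smol} on a lattice $h\N$, with all moments locally bounded. Let $\bY_s$ be a Poisson point process of intensity $c_s$. For bounded $u$,
\[
\frac{d}{ds}\E u(\bY_s)-\E\,\Gamma u(\bY_s)
=\frac12\int\E\big[D_xu(\bY_s)\,\la\bY_s-c_s,K(x,\cdot)\ra\big]\,c_s(dx).
\]
\end{lemma}

\begin{proof}
Differentiating the Poisson probabilities gives $\frac{d}{ds}\E u(\bY_s)=\int\E D_xu(\bY_s)\,\dot c_s(dx)$. By \eqref{E:smol} this equals
\[
\frac12\iint K(x,y)\,\E[D_{x+y}u-D_xu-D_yu](\bY_s)\,c_s(dx)c_s(dy).
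\]
Mecke's formula \cite[Chapter 4]{LP} states that $\E\sum_{y\in\bY_s}F(y,\bY_s)=\int\E F(y,\bY_s+\delta_y)\,c_s(dy)$. Applied twice, it shows that $\E\,\Gamma u(\bY_s)$ is the same double integral with the additional term $-D_xD_yu$ in the bracket. Applied once more, it gives
\[
\int K(x,y)\,\E D_yD_xu(\bY_s)\,c_s(dy)=\E\big[D_xu(\bY_s)\la\bY_s-c_s,K(x,\cdot)\ra\big].\qedhere
\]
\end{proof}

\noindent\textbf{Conventions.} $\Lip$ denotes the Lipschitz constant with respect to $d$. Sorting does not increase $l^1$ distances, so $d(\bx,\by)\le\sum_i|x_i^\gamma-y_i^\gamma|$ however the blocks are labelled. Let $\mathcal F$ be the set of absolutely continuous $f$ with $f(0)=0$ and $|f'(x)|\le\gamma x^{\gamma-1}$. For $f\in\mathcal F$ the map $\bx\mapsto\la\bx,f\ra$ is $1$-Lipschitz. Since $q_z/(4A^2)\in\mathcal F$, we have $\Lip R\le4A^2$ and $R\le4A^2S$.

\medskip
\noindent\textbf{Plan of the paper.} Section \ref{S:aux} contains two estimates that hold for all $\eps$, and the proof of Theorem \ref{T:feller}. Theorem \ref{T:main} is proved in Section \ref{S:main}, Theorem \ref{T:giant} in Section \ref{S:giant}, and Proposition \ref{P:smol} in Section \ref{S:smol}.

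\section{Some auxiliary estimates}\label{S:aux}

In this section $\eps$ is arbitrary. As in \cite{KL} we apply the generator to a moment, but we truncate it first. Let
\[
f_r(x)=x(x\wedge r)^{\gamma-1}\in\mathcal F,\qquad \chi_r(\bx)=\la\bx,f_r\ra .
\]
The blocks larger than $r$ have total mass at most $r^{1-\gamma}\chi_r$. Hence
\begin{equation}\label{E:chiS}
x_1\le r\vee r^{1-\gamma}\chi_r(\bx),\qquad S\le\chi_r+(r^{1-\gamma}\chi_r)^\gamma .
\end{equation}
It follows that a subset of $\lgam$ is relatively compact if and only if $\chi_r\to0$ uniformly on it as $r\to0$. Likewise, a sequence of random configurations is tight if and only if $\lim_{r\to0}\limsup_n\p(\chi_r\ge v)=0$ for every $v>0$. Both $\chi_r$ and $S$ are non-decreasing under merging.

\begin{lemma}\label{L:chi}
Let $\bX$ start from a finite configuration $\bx$, and let $0<v\le1/(16At)$. Then
\[
\p\big(\chi_r(\bX(t))\ge v\big)\le2\chi_r(\bx)/v .
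\]
If $\chi_r(\bx)\le v/4$, the same probability is at most $\exp(-v/(8r^\gamma))$.
\end{lemma}

\begin{proof}
Let $y\le x$. If $y\ge r$ then $\Delta f_r(x,y)=0$. Otherwise
\[
0\le\Delta f_r(x,y)\le f_r(x+y)-f_r(x)\le4y(x\wedge r)^{\gamma-1}\le 4r^\gamma .
\]
As $K(x,y)\le Axy^{\gamma-1}$, we get $K\Delta f_r\le4Af_r(x)f_r(y)$, and so $\Gamma\chi_r\le2A\chi_r^2$.

Stop the process when $\chi_r$ first reaches $[v,\infty)$. Then $e^{-2Avs}\chi_r(\bX(s))$ is a supermartingale, which gives the first bound. With $\lambda=1/(4r^\gamma)$ the jumps of $\lambda\chi_r$ are at most $1$, so $\Gamma e^{\lambda\chi_r}\le2\lambda e^{\lambda\chi_r}\Gamma\chi_r$. Thus $\exp(\lambda\chi_r(\bX(s))-4A\lambda v^2s)$ is also a supermartingale, which gives the second bound.
\end{proof}

The semigroup need not preserve Lipschitz functions, because perturbations grow at the random rate $R(\bX(t))$. We obtain a deterministic bound by killing the process at the rate by which $R$ exceeds a prescribed function.

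\begin{proposition}\label{P:lip}
Let $\rho\ge0$ be bounded and piecewise continuous on $[s,t]$, let $\Pi_r=(R-\rho(r))_+$, and let $|\Phi|\le1$. For finite $\bx$ put
\[
u_s(\bx)=\E\Big[\Phi(\bX(t))\exp\Big(-\int_s^t\Pi_r(\bX(r))\,dr\Big)\ \Big|\ \bX(s)=\bx\Big].
\]
Then
\[
\Lip u_s\le e^{\int_s^t\rho}\,\Lip\Phi+4A^2\int_s^te^{\int_s^r\rho}\,dr .
\]
\end{proposition}

\begin{proof}
It suffices to work with symmetric continuous functions on $\Omega=\{\bx\in[0,\infty)^m:\sum x_i\le M\}$, where $m,M$ are fixed and $K(0,\cdot)=0$. On these functions $\Gamma-\Pi_r$ is a bounded operator. So $u_s$ is the uniform limit of Euler schemes with steps
\[
\tilde u=u+h(\Gamma u-\Pi_ru)=\Big(1-h\Pi_r-h\sum_{i<j}K(x_i,x_j)\Big)u(\bx)+h\sum_{i<j}K(x_i,x_j)u(\bx^{ij}).
\]
For small $h$ the coefficients are non-negative, so the bound $|u|\le1$ is preserved. It remains to show that
\begin{equation}\label{E:step}
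\Lip\tilde u\le(1+h\rho(r))\Lambda+4A^2h,\qquad \Lambda:=\Lip u.
\end{equation}

One can pass from $\bx$ to $\bx\wedge\by$ and then to $\by$ inside $\Omega$, changing one coordinate at a time. By symmetry it is therefore enough to bound $|\partial_1\tilde u|/(\gamma x_1^{\gamma-1})$ almost everywhere on each line parallel to the first axis.

The $x_1$-derivative of $u(\bx^{1j})$ is at most $\Lambda\gamma(x_1+x_j)^{\gamma-1}$ in absolute value. Those of $u(\bx)$ and of $u(\bx^{ij})$, $i,j>1$, are at most $\Lambda\gamma x_1^{\gamma-1}$. Moreover $|\partial_xK|\le AK/x$. Matching the merged block with the larger of its two parts gives
\[
d(\bx^{1j},\bx)\le(x_1+x_j)^\gamma-|x_1^\gamma-x_j^\gamma| .
\]
Consequently
\[
\frac{|\partial_1\tilde u(\bx)|}{\gamma x_1^{\gamma-1}}\le\Lambda\Big(1-h\Pi_r(\bx)+h\sum_{j>1}\Theta(x_1,x_j)\Big)+4A^2h,
\]
where, with $\theta=y/x$,
\[
\Theta(x,y)=K(x,y)\Big\{(1+\theta)^{\gamma-1}-1+\frac A\gamma\big[(1+\theta)^\gamma-|1-\theta^\gamma|\big]\Big\}.
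\]
Put $p=\theta\wedge\theta^{\gamma-1}$. Since $1<\gamma\le2$,
\[
K(x,y)\le Ay^\gamma/p,\qquad(1+\theta)^{\gamma-1}-1\le p,\qquad(1+\theta)^\gamma-1-\theta^\gamma\le\gamma p .
\]
Also $1+\theta^\gamma-|1-\theta^\gamma|=2p\,(\theta\wedge\theta^{-1})^{\gamma-1}$. Therefore $\Theta(x,y)\le q_x(y)$, and $\sum_{j>1}\Theta(x_1,x_j)\le R(\bx)$. As $R-\Pi_r\le\rho(r)$, we obtain \eqref{E:step}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:feller}]
By Lemma \ref{L:chi}, finite coalescents with tight initial laws stay in a compact set up to any given time $t_0$, with probability uniformly close to one.

Let $\mathcal C$ be a relatively compact set of finite configurations, and let $\eta>0$. Choose a constant $\rho$ such that $\p_\bx(4A^2S(\bX(t_0))>\rho)\le\eta$ for $\bx\in\mathcal C$. With this $\rho$, the killing in Proposition \ref{P:lip} changes expectations by at most $\eta$. Hence
\begin{equation}\label{E:equi}
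|\E_\bx\Phi(\bX(t))-\E_\by\Phi(\bX(t))|\le2\eta+C(\rho,t_0)\,d(\bx,\by)
\end{equation}
for all $\bx,\by\in\mathcal C$, $t\le t_0$ and $\Phi$ with $|\Phi|\le1$, $\Lip\Phi\le1$. Finite configurations are dense, so the transition kernels have a unique weakly continuous extension to $\lgam$. By continuity the extension is a semigroup, and convergence of initial laws implies convergence of finite-dimensional laws.

For each finite $\bx$ we have $\E_\bx[1\wedge d(\bX(h),\bx)]\to0$ as $h\to0$, and by \eqref{E:equi} this is uniform on $\mathcal C$. Together with the strong Markov property and compact containment, this verifies Aldous' tightness criterion \cite[Chapter 16]{Kal}. Thus finite coalescents whose initial laws converge also converge in the Skorokhod space. This gives the c\`adl\`ag extension, and continuity at all initial states follows by a diagonal argument. Uniqueness follows from density.

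Finally, fix $\bx\in\lgam$ and $t>0$, and let $v=1/(16At)$. For all small $r$, every truncation of $\bx$ has $\chi_r\le v/4$. By Lemma \ref{L:chi}, \eqref{E:chiS} and a passage to the limit,
\[
\p_\bx\big(S(\bX(t))>v+v^\gamma r^{-\gamma(\gamma-1)}\big)\le\exp(-v/(8r^\gamma))
\]
for all small $r$. So all moments are finite.
\end{proof}

\section{$\bZ^n(t)$ converges at all times}\label{S:main}

We take $\eps_0<1$ so small that Proposition \ref{P:smol} holds, that $\gamma\ge15/8$, and that
\begin{equation}\label{E:margin}
\kappa<1+\zeta/2 .
\end{equation}
This is possible by \eqref{E:exponents}, and because Euler's identity and \eqref{E:class} give $\gamma\ge2-2\eps$. In this section and the next, constants depend only on $K$ unless stated otherwise.

The process $\bZ^n$ is a $K$-coalescent started at time $s_n=-t_g/w_n$. For $s\in[s_n,0)$ let $c^n_s$ be the image of $n\,c_{t_g+w_ns}$ under $x\mapsto x/L_n$. It solves the differential equation in \eqref{E:smol} and has the same shape as $c_{t_g+w_ns}$. Since $w_n=L_n^{-\sigma}$ and $nw_n^\zeta=1$, Proposition \ref{P:smol}(i) shows that its typical mass and number of blocks satisfy
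\begin{equation}\label{E:scales}
\xi\asymp|s|^{-1/\sigma},\qquad N\asymp|s|^\zeta,\qquad N\xi^\gamma\asymp|s|^{-1},
\end{equation}
uniformly in $n$ and $s$. Let $\bY^n_s$ be a Poisson point process of intensity $c^n_s$.

\subsection{Argument for negative times}
For all $f\in\mathcal F$ and measures $c,c'$,
\[
|\la c-c',f\ra|\le\int_0^\infty|c(r,\infty)-c'(r,\infty)|\,\gamma r^{\gamma-1}dr .
\]
A Poisson variable of mean $\ell$ has mean absolute deviation at most $2\ell\wedge\sqrt\ell\le2\ell^{2/3}$. By Proposition \ref{P:smol}(ii), the shape of $c^n_s$ gives mass at most $C(r^{-7/4}\wedge r^{-4})$ to $(r,\infty)$. Therefore
\begin{equation}\label{E:fluct}
\E\sup_{f\in\mathcal F}|\la\bY^n_s-c^n_s,f\ra|\le C\xi^\gamma N^{2/3}\le C|s|^{-1-\zeta/3}.
\end{equation}

Set $\rho_n(s)=(\kappa/|s|)\vee R(c^n_s)$. We have $R(c^n_s)=w_nR(c_{t_g+w_ns})$. So by Proposition \ref{P:smol}(iii) there is $\delta_0>0$ such that $\rho_n(s)=\kappa/|s|$ whenever $w_n|s|\le\delta_0$. Since $\int_0^{t_g-\delta_0}R(c_t)\,dt<\infty$,
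\begin{equation}\label{E:rho}
\exp\int_s^r\rho_n\le C(|s|/|r|)^\kappa,\qquad s_n\le s\le r<0 .
\end{equation}

\begin{proposition}\label{P:compare}
For $1\le T\le|s_n|$ and $|\Phi|\le1$,
\begin{align}
\big|\E\Phi(\bZ^n(-T))-\E\Phi(\bY^n_{-T})\big|&\le C\big(T^{-1-\zeta/2}\Lip\Phi+T^{-\zeta/3}\big),\label{E:compare}\\
1-\E\exp\Big(-\int_{s_n}^{-T}\big(R(\bZ^n(s))-\rho_n(s)\big)_+ds\Big)&\le CT^{-\zeta/3}.\label{E:kill}
\end{align}
\end{proposition}

\begin{proof}
Let $u_s$ and $\Pi_s$ be as in Proposition \ref{P:lip}, with $\rho=\rho_n$ and final time $-T$. By \eqref{E:rho},
\[
\Lip u_s\le\Lambda_s:=C(\Lip\Phi+T)(|s|/T)^\kappa .
\]
The backward equation reads $\partial_su_s=-\Gamma u_s+\Pi_su_s$. Also $|D_xu_s|\le\Lambda_sx^\gamma$, and $\la\bY^n_s,K(x,\cdot)\ra$ has variance $\la c^n_s,K(x,\cdot)^2\ra$. So Lemma \ref{L:poisson} gives
\[
\Big|\frac d{ds}\E u_s(\bY^n_s)\Big|\le\Lambda_s\int x^\gamma\la c^n_s,K(x,\cdot)^2\ra^{1/2}c^n_s(dx)+\E\,\Pi_s(\bY^n_s).
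\]
We have $K(x,y)\le A(x^{\gamma-1}+x)(y^{\gamma-1}+y)$ and $2\gamma-2\ge7/4$. By Proposition \ref{P:smol}(ii) and \eqref{E:scales}, the integral is at most
\[
C\xi^{2\gamma}N^{3/2}\le C|s|^{-2-\zeta/2}.
\]
Since $\Pi_s(\bY^n_s)\le|R(\bY^n_s)-R(c^n_s)|$, the last term is at most $C|s|^{-1-\zeta/3}$ by \eqref{E:fluct}.

At time $s_n$ the configurations $\bZ^n$ and $\bY^n$ consist of $n$ and of Poisson$(n)$ many blocks, all of mass $1/L_n$. Their mean distance is at most $\sqrt n\,L_n^{-\gamma}\le C|s_n|^{-1-\zeta/2}$. Altogether,
\begin{align*}
\big|u_{s_n}(\bZ^n(s_n))-\E\Phi(\bY^n_{-T})\big|
&\le C\Lambda_{s_n}|s_n|^{-1-\zeta/2}+C\int_{s_n}^{-T}\big(\Lambda_s|s|^{-2-\zeta/2}+|s|^{-1-\zeta/3}\big)ds\\
&\le C(\Lip\Phi+T)T^{-1-\zeta/2}+CT^{-\zeta/3},
\end{align*}
where the second step uses \eqref{E:margin}. The choice $\Phi=1$ gives \eqref{E:kill}. This in turn allows us to remove the killing from $u_{s_n}$, which gives \eqref{E:compare}.
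\end{proof}

Apply \eqref{E:compare} to $\Phi(\bx)=1\wedge T|\la\bx-c^n_{-T},f\ra|$ and use \eqref{E:fluct}. We get a law of large numbers that is valid up to the window:
\begin{equation}\label{E:lln}
\E\big[1\wedge T|\la\bZ^n(-T)-c^n_{-T},f\ra|\big]\le CT^{-\zeta/3},\qquad f\in\mathcal F,\quad1\le T\le|s_n| .
\end{equation}

\subsection{Extension to all times}
We first prove tightness. Since $f_r(x)\le r^{\gamma-7/4}x^{7/4}$, we have $T\la c^n_{-T},f_r\ra\le C(rT^{1/\sigma})^{\gamma-7/4}$. Apply the first bound of Lemma \ref{L:chi} on the time interval $[-T,T]$, conditionally on $\bZ^n(-T)$, and then use \eqref{E:lln}. For $1\le T\le|s_n|$ this yields
\begin{equation}\label{E:tight}
\p\Big(\chi_r(\bZ^n(T))\ge\frac1{32AT}\Big)\le C\big((rT^{1/\sigma})^{\gamma-7/4}+T^{-\zeta/3}\big).
\end{equation}
Fix $t\in\R$ and $v>0$. As $\chi_r$ is non-decreasing in time, for all large $T$ we obtain
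\[
\lim_{r\to0}\limsup_n\p\big(\chi_r(\bZ^n(t))\ge v\big)\le CT^{-\zeta/3}.
\]
So $(\bZ^n(t))_n$ is tight in $\lgam$.

\begin{proof}[Proof of Theorem \ref{T:main}]
Fix $t\in\R$, a Lipschitz function $\Phi$ with $|\Phi|\le1$, and $\eta>0$. We show that $\E\Phi(\bZ^n(t))$ is a Cauchy sequence.

Choose $T_0>1+|t|$ such that the right side of \eqref{E:kill} at $T_0$ is at most $\eta$. By tightness, choose $\rho_0$ such that $\p(4A^2S(\bZ^n(t))>\rho_0)\le\eta$ for all large $n$. Define
\[
\rho(s)=\kappa/|s|\ \text{ for }s\le-T_0,\qquad\rho(s)=\rho_0\ \text{ for }-T_0<s\le t,
\]
and let $u_s$ be the corresponding function from Proposition \ref{P:lip}. It does not depend on $n$. For $T>T_0$ we have $\Lip u_{-T}\le C'T^\kappa$, with $C'$ independent of $T$. In particular $u_{-T}$ extends continuously to $\lgam$.

For fixed $T$ and large $n$ we have $\rho=\rho_n$ on $[-T,-T_0]$. Hence, by the choice of $T_0$ and $\rho_0$,
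\[
\big|\E\Phi(\bZ^n(t))-\E u_{-T}(\bZ^n(-T))\big|\le2\eta .
\]
By \eqref{E:compare} and \eqref{E:margin} we can fix $T$ so large that, for all large $n$,
\[
\big|\E u_{-T}(\bZ^n(-T))-\E u_{-T}(\bY^n_{-T})\big|\le C\big(C'T^{\kappa-1-\zeta/2}+T^{-\zeta/3}\big)\le\eta .
\]

By Proposition \ref{P:smol}, $c^n_{-T}$ converges vaguely to the image of $N_*T^\zeta g_*$ under $x\mapsto\xi_*T^{-1/\sigma}x$, and $\la c^n_{-T},x^{7/4}+x^4\ra$ is bounded in $n$. Thus the points of $\bY^n_{-T}$ above $r$ converge in law for almost every $r$, and the mean contribution to $S$ of the points below $r$ tends to $0$ with $r$, uniformly in $n$. So $\bY^n_{-T}$ converges in law in $\lgam$, and $\E u_{-T}(\bY^n_{-T})$ converges. The upper and lower limits of $\E\Phi(\bZ^n(t))$ therefore differ by at most $6\eta$.

Together with tightness, this shows that $\bZ^n(t)$ converges in law for every $t$. By Theorem \ref{T:feller}, $\bZ^n$ converges on each $[t_0,\infty)$ to a $K$-coalescent. These limits are consistent and define $\bX^*$.

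Finally, take $f(x)=x^\gamma$ in \eqref{E:lln} and let $n\to\infty$. We find that $TS(\bX^*(-T))\to N_*\xi_*^\gamma\la g_*,x^\gamma\ra$ in probability as $T\to\infty$. This constant is finite and positive, since $\la g_*,x^{7/4}+x^4\ra<\infty$ and $\la g_*,x^2\ra=1$.
\end{proof}

\section{Consequences for the largest block}\label{S:giant}

The upper bound in Theorem \ref{T:giant} will follow from \eqref{E:tight}. For the lower bound we use a concave-moment argument of the kind that is standard in proofs of gelation; compare \cite{Jeon,Rez}.

\begin{lemma}\label{L:gel}
Suppose that a finite $K$-coalescent starts with at least $m$ blocks of mass at least $r$. Then the first time at which some block has mass at least $mr/8$ has mean at most $C/(mr^\gamma)$.
\end{lemma}

\begin{proof}
Mark $m$ such blocks. The weight of a later block is the number of marked blocks that it contains. Let $\Psi\le m$ be the sum of the square roots of the weights, and let $m_j$ be the number of blocks with weight in $[2^j,2^{j+1})$.

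No merger increases $\Psi$, and a merger of two blocks of class $j$ decreases it by at least $(2-\sqrt2)2^{j/2}$. By \eqref{E:class}, $K$ is increasing in each variable, so each such pair merges at rate at least $(2^jr)^\gamma$.

While all weights are below $m/8$, the classes with $m_j=1$ carry total weight less than $m/2$. Since $\gamma>3/2$, the Cauchy--Schwarz inequality then shows that $\Psi$ decreases at mean rate at least
\[
C^{-1}r^\gamma\sum_{j:\,m_j\ge2}m_j^2\,2^{j(\gamma+1/2)}\ge C^{-1}r^\gamma\Big(\sum_{j:\,m_j\ge2}m_j2^j\Big)^2\ge C^{-1}r^\gamma m^2,
\]
where $C$ changes from one expression to the next. The claim follows by optional stopping.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:giant}]
If $T=\delta_n/w_n\to\infty$, then $Z^n_1(-T)^\gamma\le S(\bZ^n(-T))\to0$ in probability, by \eqref{E:lln} and \eqref{E:scales}. This is the first claim.

Next, $L_n(\delta/w_n)^\beta=n\delta^\beta$. So the other claims follow once we show the following. For each $\eta\in(0,1)$ there are $C_\eta$ and $t_\eta$ such that
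\[
\p\big(C_\eta^{-1}t^\beta\le Z^n_1(t)\le C_\eta t^\beta\big)\ge1-C\eta\qquad\text{for all $n$ and }t_\eta\le t\le|s_n| .
\]

For the upper bound use \eqref{E:tight} with $T=t$ and $r=\eta^{8}t^{-1/\sigma}$. For large $t$, outside an event of probability $C\eta$, \eqref{E:chiS} gives
\[
Z^n_1(t)\le r\vee(r^{1-\gamma}/t)\le C_\eta t^{(\gamma-1)/\sigma-1}=C_\eta t^\beta .
\]

For the lower bound let $T=\eta t$, and let $\xi,N,g$ refer to $c^n_{-T}$. We have $\int_{x>1/2}x^3g(dx)\ge1/2$ and $\la g,x^4\ra\le C$, so $g(1/2,\infty)\ge1/C$ by H\"older's inequality. The function
\[
f(x)=\big((x\wedge\tfrac\xi2)^\gamma-(\tfrac\xi4)^\gamma\big)_+\in\mathcal F
\]
satisfies $f\le\xi^\gamma\mathbf 1_{\{x>\xi/4\}}$ and $\la c^n_{-T},f\ra\ge N\xi^\gamma/C$. By \eqref{E:lln} and \eqref{E:scales}, with probability at least $1-CT^{-\zeta/3}$ the configuration $\bZ^n(-T)$ has at least $N/C$ blocks of mass at least $\xi/4$.

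On this event, Lemma \ref{L:gel} shows that a block of mass at least $N\xi/C\asymp T^\beta$ appears after a further time with mean at most $CT$. By Markov's inequality it is present at time $t$, except with probability $C\eta$.
\end{proof}

\section{Proof of Proposition \ref{P:smol}}\label{S:smol}

We show that the evolution of shapes is a contraction in a weighted metric of Zolotarev type. For the solvable kernels, contraction after matching moments was proved with Laplace transforms in \cite{CLT}. A perturbative scheme near the constant kernel is carried out in \cite{CT}. In this section all constants $C$ are absolute and $\eps$ is small. Recall that $2-2\eps\le\gamma\le2$.

\subsection{The rescaled equation}
Let
\[
Q_k(g,f)=\frac12\iint xy\,k(x,y)\Delta f(x,y)\,g(dx)g(dy).
\]
We use the time $s=\int_0^tN\xi^\gamma\,dt'$, and write $g_s$ for the shape of $c_t$. For $f\in C^1(0,\infty)$ with $f$ and $f'$ of polynomial growth, \eqref{E:smol} becomes
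\begin{equation}\label{E:resc}
\frac d{ds}\la g_s,f\ra=Q_k(g_s,f)+\alpha\la g_s,f\ra-b\la g_s,xf'\ra,
\end{equation}
where $\alpha=-\frac d{ds}\log N$ and $b=\frac d{ds}\log\xi$. Taking $f=x^2$ and $f=x^3$ gives
\begin{equation}\label{E:ab}
\alpha=2Q_k(g_s,x^3)-3Q_k(g_s,x^2),\qquad b=Q_k(g_s,x^3)-Q_k(g_s,x^2).
\end{equation}

Let $(g^0_s)_{s\ge0}$ be the shapes for $k=1$. In that case $\alpha=3$, $b=2$, $\xi=(1-t)^{-2}$, $N=(1-t)^3$, and $c_t(\{j\})=j^{j-2}t^{j-1}e^{-jt}/j!$; see \cite[Section 8]{MP}. Stirling's formula gives $c_t(\{j\})\le Cj^{-5/2}e^{-j(1-t)^2/2}$, and hence
\begin{equation}\label{E:ref}
\sup_s\la g^0_s,x^{5/3}+x^5\ra<\infty .
\end{equation}
It also shows that, as $s\to\infty$, $x^2g^0_s(dx)$ converges weakly to the law of $U$, the square of a standard normal variable.

Put $W(x)=x^{3/4}+x^3$. We call $f$ \emph{admissible} if $f''$ is locally absolutely continuous and $|x^jf^{(j)}(x)|\le xW(x)$ for $0\le j\le3$. Both $x^2$ and $x^3$ are multiples of admissible functions.

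\begin{lemma}\label{L:comm}
For admissible $f$,
\begin{align}
\big|\partial_x^3(k\Delta f)-k\,\partial_x^3\Delta f\big|&\le C\eps(1+x^{-9/4})W(y),\label{E:comm}\\
\big|Q_k(g^0_s,f)-Q_1(g^0_s,f)\big|&\le C\eps .\label{E:resid}
\end{align}
\end{lemma}

\begin{proof}
For $j=0,1,2$ we have $|x^j\partial_x^j\Delta f|\le C(x\wedge y)W(x\vee y)$. If $y\le x$, this follows from the mean value theorem and $|f(y)|\le yW(y)$. If $y>x$, it follows by symmetry for $j=0$, and by bounding $f^{(j)}(x+y)$ and $f^{(j)}(x)$ separately for $j=1,2$. Since $3/4\le\gamma-1\le1$, we also have $(1+k)(x\wedge y)\le CW(x\wedge y)$. Therefore
\[
(1+k)\,|x^j\partial_x^j\Delta f|\le CW(x)W(y),\qquad j=0,1,2 .
\]
Now \eqref{E:comm} follows from Leibniz' rule and \eqref{E:class}. By \eqref{E:class} we also have $|\log k|\le\eps(|\log x|+|\log y|)$, so
\[
|k-1|\le C\eps(x^{1/12}+x^{-1/12})(y^{1/12}+y^{-1/12}).
\]
Together with \eqref{E:ref} this gives \eqref{E:resid}.
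\end{proof}

\subsection{Contraction}
Let $B=1+\sup_s\la g^0_s,xW\ra$. Fix an absolute constant $\lambda\in(0,1]$ such that
\begin{equation}\label{E:lambda}
8B\lambda x^{\gamma-4}\le\tfrac12+\tfrac\lambda4x^{-9/4}\qquad\text{for all }x>0,\ \gamma\in[\tfrac{15}8,2],
\end{equation}
and put $\omega(x)=1+\lambda x^{-9/4}$.

Let $g,\tilde g$ be two of the shapes $g_s,g^0_s$. They are finite measures, supported away from $0$, with all moments finite. The signed measure $\nu(dx)=x(g-\tilde g)(dx)$ annihilates $x$ and $x^2$. Define
\[
G(z)=\tfrac12\la\nu,(x-z)_+^2\ra,\qquad\|g-\tilde g\|=\int_0^\infty|G(z)|\,\omega(z)\,dz .
\]
Let $\phi_z(x)=\frac12(x-z)_+^2$ for $z\ge1$, and $\phi_z(x)=\frac12(z^2-(z-x)_+^2)$ for $z<1$. The two formulas differ by a combination of $x$ and $x^2$, so $G(z)=\la\nu,\phi_z\ra$. In particular $G(z)=O(z^2)$ at $0$. Also $G$ is $C^1$, and it decays faster than any power at infinity.

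If $|\psi(z)|\le C(z^{-9/4}+z^p)$ for some $p$, then $\phi=\int\psi(z)\phi_z\,dz$ satisfies
\[
\phi'''=\psi,\qquad\phi'(1)=\phi''(1)=0,\qquad\phi(0+)=0.
\]
If moreover $|\psi|\le\omega$, three integrations show that $x\phi/C$ is admissible. Any other function with third derivative $\psi$ that vanishes at $0$ differs from $\phi$ by a combination of $x$ and $x^2$. For all these functions,
\begin{equation}\label{E:dual}
\la\nu,\phi\ra=\int_0^\infty G\,\phi'''\,dz .
\end{equation}
Taking $\phi=W$, and then $\psi=\omega\sgn G$, we get
\begin{equation}\label{E:moments}
|\la g-\tilde g,xW\ra|\le\frac6\lambda\|g-\tilde g\|,\qquad\|g-\tilde g\|\le C\la g+\tilde g,xW\ra .
\end{equation}

Put $\mu(dy)=\frac12y(g+\tilde g)(dy)$, so that $\la\mu,y\ra=1$. For admissible $f$ and fixed $y$, \eqref{E:dual} applies to the function $x\mapsto k\Delta f$. By symmetry,
\begin{equation}\label{E:Qdiff}
Q_k(g,f)-Q_k(\tilde g,f)=\iint k\Delta f\,\nu(dx)\mu(dy)=\int\mu(dy)\int_0^\infty G(x)\,\partial_x^3(k\Delta f)\,dx .
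\end{equation}
For $f=x^2$ and $f=x^3$ we have $\partial_x^3\Delta f=0$. So if $\la\mu,W\ra\le B$, then \eqref{E:comm} gives
\begin{equation}\label{E:Qlip}
|Q_k(g,x^j)-Q_k(\tilde g,x^j)|\le C\eps\|g-\tilde g\|,\qquad j=2,3 .
\end{equation}

\begin{lemma}\label{L:contract}
Let $\tilde g_s$ be either $g^0_s$, or $g_{s+h}$ for a fixed $h>0$. Consider an interval on which $\|g_s-g^0_s\|\le\lambda/6$ and $\la\tilde g_s,xW\ra\le B$. Almost everywhere on it,
\[
\frac d{ds}\|g_s-\tilde g_s\|\le-\frac18\|g_s-\tilde g_s\|+C\eps .
\]
If $\tilde g_s=g_{s+h}$, the term $C\eps$ can be omitted.
\end{lemma}

\begin{proof}
By \eqref{E:moments} we have $\la g_s,xW\ra\le B$, and so $\la\mu,W\ra\le B$. By \eqref{E:ab}, \eqref{E:resid} and \eqref{E:Qlip},
\begin{equation}\label{E:abclose}
|\alpha-3|+|b-2|\le C\eps .
\end{equation}
Let $\tilde k,\tilde\alpha,\tilde b$ be the coefficients in the equation \eqref{E:resc} for $\tilde g$. At the time considered, put $\psi=\omega\sgn G$, $\phi=\int\psi(z)\phi_z\,dz$ and $f=x\phi$. Almost everywhere $\frac d{ds}\|g-\tilde g\|=\int\psi\,\partial_sG\,dz$. We compute $\partial_sG$ from \eqref{E:resc} with test function $x\phi_z$, using $\la\nu,x\phi_z'\ra=2G-zG'$. This gives $\frac d{ds}\|g-\tilde g\|=I_1+I_2+I_3$, where
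\begin{align*}
I_1&=\int\psi\,\big((\alpha-3b)G+bzG'\big)\,dz,\qquad I_2=Q_k(g,f)-Q_k(\tilde g,f),\\
I_3&=(\alpha-\tilde\alpha)\la\tilde g,f\ra-(b-\tilde b)\la\tilde g,xf'\ra+Q_k(\tilde g,f)-Q_{\tilde k}(\tilde g,f).
\end{align*}

\emph{The term $I_1$.} Integration by parts and \eqref{E:abclose} give
\[
I_1=\int|G|\big((\alpha-4b)\omega-bz\omega'\big)dz\le\int|G|\big(-5-\tfrac\lambda2z^{-9/4}+C\eps\omega\big)dz .
\]

\emph{The term $I_2$.} Since $f'''=x\psi+3\phi''$,
\[
\partial_x^3\Delta f=x\big(\psi(x+y)-\psi(x)\big)+y\psi(x+y)+3\int_x^{x+y}\psi .
\]
We have $G\psi=|G|\omega$ and $|\psi|\le\omega$, and $\omega$ is decreasing. So the first summand, multiplied by $G(x)$, is non-positive, and
\[
G(x)\,\partial_x^3\Delta f\le4|G(x)|\int_x^{x+y}\omega\le4|G(x)|\big(y+\lambda(x\wedge y)x^{-9/4}\big).
\]
The last condition in \eqref{E:class} gives $k\le1+C\eps(1+x^{-1/4}+y^{-1/4})$ and $(x\wedge y)k\le2y^{3/4}x^{\gamma-7/4}$. Hence
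\[
\int y\,k\,\mu(dy)\le1+C\eps\omega(x),\qquad\int(x\wedge y)\,k\,\mu(dy)\le2Bx^{\gamma-7/4}.
\]
By \eqref{E:Qdiff}, \eqref{E:comm} and \eqref{E:lambda},
\[
I_2\le\int|G|\big(\tfrac92+\tfrac\lambda4z^{-9/4}+C\eps\omega\big)dz .
\]
Thus $I_1+I_2\le(-\frac14+C\eps)\|g-\tilde g\|$.

\emph{The term $I_3$.} Since $f/C$ is admissible, $|\la\tilde g,f\ra|+|\la\tilde g,xf'\ra|\le C$. If $\tilde g=g^0$, then $|I_3|\le C\eps$ by \eqref{E:abclose} and \eqref{E:resid}. In the other case $\tilde k=k$, and $|I_3|\le C\eps\|g-\tilde g\|$ by \eqref{E:ab} and \eqref{E:Qlip}. The lemma follows for small $\eps$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{P:smol}]
We have $g_0=g^0_0$. Lemma \ref{L:contract} and a continuity argument show that, for small $\eps$,
\begin{equation}\label{E:close}
\|g_s-g^0_s\|\le C\eps<\lambda/6,\qquad\la g_s,xW\ra\le B
\end{equation}
as long as $g_s$ is defined. So \eqref{E:abclose} holds throughout. If $s$ ranged over a bounded interval, then $N$ and $\xi$ would be bounded above and below. Then $t_g$ would be finite and $\la c_t,x^2\ra$ bounded, which is impossible. So $g_s$ is defined for all $s\ge0$.

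\emph{Parts (i) and (ii).} Lemma \ref{L:contract} and \eqref{E:moments} give $\|g_s-g_{s+h}\|\le Ce^{-s/8}$ for all $s,h>0$. By \eqref{E:dual}, $g_s$ converges vaguely to a measure $g_*$. With \eqref{E:close} this proves (ii). By \eqref{E:Qlip}, $\alpha$ and $b$ converge exponentially fast to limits $\alpha_*$ and $b_*$. Hence $Ne^{\alpha_*s}$ and $\xi e^{-b_*s}$ have positive finite limits. Since $\gamma b_*-\alpha_*=1+O(\eps)$, we get $t_g<\infty$ and
\begin{equation}\label{E:delta}
\delta=\int_s^\infty\frac{ds'}{N\xi^\gamma}\sim\frac1{(\gamma b_*-\alpha_*)N\xi^\gamma}.
\end{equation}
This gives (i) with $\tau=1+\alpha_*/b_*$.

\emph{The expansion \eqref{E:tau}.} By \eqref{E:Qlip} and \eqref{E:close}, $Q_k(g_s,x^j)=Q_k(g^0_s,x^j)+O(\eps^2)$ for $j=2,3$. Let $U'$ be an independent copy of $U$. As $s\to\infty$,
\[
Q_k(g^0_s,x^2)\to\E k(U,U')=1+O(\eps),\qquad Q_k(g^0_s,x^3)\to\tfrac32\E[(U+U')k(U,U')].
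\]
The sum $U+U'$ is exponential with mean $2$ and is independent of $U/U'$. As $k$ has degree $\gamma-2$, the second limit is $3(\gamma-1)$ times the first. By \eqref{E:ab},
\[
\tau-1=\frac{6\gamma-9}{3\gamma-4}+O(\eps^2)=\frac34\gamma+O(\eps^2).
\]

\emph{Part (iii).} We have $\delta R(c_t)=\delta N\xi^\gamma R(g_s)$, and $\delta N\xi^\gamma\to1+O(\eps)$ by \eqref{E:delta}. So it suffices to show that $\limsup_iR(g_{s_i})<2.485$ along any sequences $\eps_i\to0$, $K_i\in\cK_{\eps_i}$ and $s_i\to\infty$.

By \eqref{E:close}, the probability measures $y^2g_{s_i}(dy)$ converge weakly to the law of $U$, and their integrals of $y^{-1/4}+y^2$ are bounded. The functions $y^{-2}q_z(y)$ are bounded by $C(1+y^{-1/8})$. They converge to $2+e^{-|\log y-\log z|}$, uniformly in $z$ and locally uniformly in $y$, and this limit family is equicontinuous in $y$. Therefore
\[
R(g_{s_i})\to2+\sup_z\E e^{-|\log U-\log z|}.
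\]
The density of $\log U$ at the point $\log y$ is $(y/2\pi)^{1/2}e^{-y/2}\le(2\pi e)^{-1/2}$, and $\int_\R e^{-|v|}dv=2$. So the limit is at most $2+2(2\pi e)^{-1/2}<2.485$.
\end{proof}

\end{document}
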